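\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Volr}{\Vol_R}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\G}{\Gamma\backslash}

\begin{document}
\title[A positive mass formula for the renormalized volume]{A positive mass formula for the renormalized volume of convex co-compact hyperbolic $3$-manifolds}
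\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized volume of any convex co-compact hyperbolic $3$-manifold is the sum of two explicit non-negative integrals, minus the measure of the set of round circles separating the limit set. If there is no such circle, the renormalized volume is at least half the simplicial volume of the double, whether or not the boundary is compressible, and it vanishes only for Fuchsian manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The renormalized volume $\Volr$ attaches a finite number to a convex co-compact hyperbolic $3$-manifold $M$, whose Riemannian volume is infinite. It goes back to Henningson--Skenderis~\cite{HS} and Krasnov~\cite{Kr}, and it agrees with the Liouville action studied by Takhtajan--Teo~\cite{TT}. Krasnov--Schlenker~\cite{KS} described it by means of equidistant surfaces. Guided by the analogy with the positive mass theorem, Ciobotaru--Moroianu~\cite{CM} asked whether $\Volr$ is positive for all convex co-compact manifolds, or at least for the quasi-Fuchsian ones. They proved that it is for almost-Fuchsian manifolds that are not Fuchsian.

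The question has since been settled when the boundary is incompressible. Bridgeman--Brock--Bromberg~\cite{BBB} showed that the infimum of $\Volr$ over the deformation space is then $\frac12v_3\|DM\|$, where $\|DM\|$ is the simplicial volume of the double and $v_3$ is the volume of the regular ideal tetrahedron. The acylindrical case is due to Vargas Pallete~\cite{VP1}. Mazzoli~\cite{Maz} found the same infimum for the dual volume $\Vol(C)-\frac12L$, where $C$ is the convex core and $L$ is the length of its bending lamination. These quantities are related, for every $M$, by the inequalities
\begin{equation}\label{chain}
\Vol(C)-\tfrac12L\leq\Volr(M)\leq\Vol(C)-\tfrac14L
\end{equation}
of Schlenker~\cite{Sch}, Bridgeman--Canary~\cite{BC} and Bridgeman--Brock--Bromberg~\cite{BBB}. The proofs in \cite{BBB,Maz} follow a gradient flow on the deformation space, and they use incompressibility in an essential way.

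For compressible boundary, positivity fails. Schottky manifolds of negative renormalized volume are studied by Vargas Pallete~\cite{VP2} and Cremaschi--Giovannini--Schlenker~\cite{CGS}, in connection with a conjecture of Maldacena. The lower bounds available in this case come from \eqref{chain} and from estimates on $L$ in terms of the shortest compressible curve \cite{BC,BBB}. They lose a multiple of the Euler characteristic of the boundary, however long that curve may be, and they do not say what makes $\Volr$ negative.

In this paper we identify the obstruction. For every convex co-compact $M$ we prove the identity
\begin{equation}\label{intro}
\Volr(M)=\nu(M)+\cE(M)-\mu(M),
\end{equation}
in which each of $\nu$, $\cE$, $\mu$ is non-negative. The term $\nu$ is the integral over $x\in M$ of the probability that a random plane through $x$ cuts the limit set in a set whose convex hull contains $x$. The term $\cE$ is an energy comparing the Thurston and Poincar\'e metrics at infinity. The term $\mu$ is the M\"obius-invariant measure, modulo $\pi_1(M)$, of the set of \emph{round circles} that miss the limit set and separate it. We show moreover that $\nu\geq\frac12v_3\|DM\|$, that this bound is sharp for every topological type, and that $\nu=0$ exactly when the limit set has Hausdorff dimension at most $1$ (Theorems~\ref{thm:main} and~\ref{thm:nu}).

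Thus $\Volr$ can be negative only in the presence of a separating circle. A connected limit set has none, so \eqref{intro} displays the renormalized volume of a quasi-Fuchsian manifold as a sum of non-negative integrals, without any deformation argument. The lower bounds of \cite{BBB,Maz} extend to arbitrary boundary, with $\mu$ as the only correction. In particular they hold unchanged on non-empty open sets of manifolds with compressible boundary. The absence of separating circles is a sufficient condition for non-negativity; we do not claim that it is necessary.

The proof consists in slicing $M$ by all totally geodesic planes. For a compact convex body in $\bH^3$ this is a classical computation, see Santal\'o~\cite{San}. Solanes~\cite{Sol} and O'Hara--Solanes~\cite{OS} applied integral geometry of this kind to complete surfaces with regular ideal boundary. Here the limit set is a fractal and the slices may have infinitely many ends. The sign of $\nu$ is suggested by the theorem of Connes~\cite{Con} that a measured foliation by non-compact surfaces has non-positive Euler characteristic. We argue directly, using the mass transport principle familiar from percolation theory~\cite{BLPS}. The comparison of $\nu$ with simplicial volume uses in addition a theorem of Agol--Storm--Thurston~\cite{AST}.

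\section{Convex co-compact hyperbolic $3$-manifolds}

\begin{definition}
Let $\Gamma\subset\mathrm{PSL}_2(\bC)$ be discrete, torsion-free and non-elementary, with limit set $\Lambda$ and non-empty domain of discontinuity $\Omega$. The manifold $M=\G\bH^3$ is \emph{convex co-compact} if the quotient $C$ of the convex hull of $\Lambda$ is compact. It is \emph{Fuchsian} if $\Lambda$ is a round circle.
\end{definition}

We fix such a manifold. A tilde denotes the preimage in $\bH^3$ of a subset of $M$. The conformal boundary $X=\G\Omega$ is a closed surface, possibly disconnected, of Euler characteristic $\chi<0$. We write $DM$ for the double of the compact manifold $\overline M=M\cup X$. The boundary is incompressible if and only if $\Lambda$ is connected. The set $\Lambda$ has zero area, and by Sullivan~\cite{Sul} its Hausdorff dimension $\delta$ satisfies $0<\cH^\delta(\Lambda)<\infty$.

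The boundary $\partial C$ is a hyperbolic surface, bent along a measured lamination of length $L$. When $C$ is two-dimensional, both of its sides are counted in $\partial C$, and its edge has bending angle $\pi$.

\begin{remark}\label{rem:Kj}
By Labourie~\cite{Lab}, $M\setminus C$ is foliated by smooth strictly convex surfaces of constant Gaussian curvature $k\in(-1,0)$, which tend to $\partial C$ as $k\to-1$. We choose a sequence $k_j\searrow-1$ and denote by $K_j$ the compact regions enclosed by the corresponding surfaces. The sets $\wt K_j$ are convex, contain $\wt C$ in their interior, and decrease to $\wt C$. By Gauss--Bonnet, $\Area(\partial K_j)\to2\pi|\chi|$.
\end{remark}

\subsection{Planes and circles}
Let $\cP$ be the space of oriented totally geodesic planes in $\bH^3$, and let
\[\cF=\{(x,P):P\in\cP,\ x\in P\}.\]
Denote by $\sigma_x$ the rotation-invariant probability measure on the planes through $x$. We normalize the invariant measure $dP$ on $\cP$ by the identity
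\begin{equation}\label{flag}
d\Vol(x)\,d\sigma_x(P)=dA_P(x)\,dP
\end{equation}
between invariant measures on $\cF$, where $dA_P$ is the area element of $P$. The image of $2\pi\,dP$ under $P\mapsto\partial P$ is then the measure $r^{-3}\,da\,db\,dr$ on circles of center $a+ib$ and radius $r$.

Suppose that a Borel $\Gamma$-space $Y$ admits an equivariant Borel map to $\bH^3$. The preimage of a fundamental domain is a fundamental domain in $Y$, so invariant measures can be integrated over $\G Y$. For the same reason, pushing forward an invariant measure by an equivariant map between two such spaces does not change its total mass modulo $\Gamma$. This holds for positive measures, and for signed measures of finite variation modulo $\Gamma$. We refer to it as \emph{mass transport}.

For $P\in\cP$, let $Q_P\subset P$ be the convex hull of $\Lambda\cap\partial P$. It is an ideal polygon, possibly degenerate or with infinitely many sides, and it is empty if $\Lambda\cap\partial P$ has fewer than two points. For $x\in P$ we have
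\begin{equation}\label{gap}
x\notin Q_P\iff\text{some closed arc of $\partial P\setminus\Lambda$ subtends an angle $>\pi$ at $x$.}
\end{equation}
A round circle is \emph{separating} if it lies in $\Omega$ and has points of $\Lambda$ on both sides. Equivalently, it bounds a plane $P$ with $\partial P\subset\Omega$ and $P\cap\wt C\neq\emptyset$. The set $\cP_{\mathrm{sep}}$ of these planes is open. It maps equivariantly to $\bH^3$, by taking the circumcenter of the compact set $P\cap\wt C$.

\begin{definition}
Put $p(x)=\sigma_x\{P:x\in Q_P\}$, and
\[\nu(M)=\int_Mp\,d\Vol,\qquad\mu(M)=2\pi\int_{\G\cP_{\mathrm{sep}}}dP.\]
\end{definition}

Since $p\leq1$ and $p$ vanishes outside $C$, we have $0\leq\nu\leq\Vol(C)$. Since $\cP_{\mathrm{sep}}$ is open, $\mu=0$ if and only if there is no separating circle. We shall see that $\mu$ is finite.

\section{The renormalized volume}

For $x\in\bH^3$, let $v_x$ be the visual metric of curvature $1$ on the sphere at infinity. A non-empty compact set $K\subset M$ with $\wt K$ convex determines a conformal metric on $X$, given at $\xi\in\Omega$ by
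\[h_K(\xi)=\max_{x\in\wt K}v_x(\xi).\]
The maximum is attained at a single point, where a horoball based at $\xi$ touches $\wt K$ from outside. Suppose that $\partial K$ is smooth, with induced metric $g_0$ and shape operator $A\geq0$, and write $H=\mathrm{Tr}\,A$. The normal geodesics then identify $h_K$ with $g_0((1+A)^2\cdot,\cdot)$. The Gauss equation and Gauss--Bonnet give
\begin{equation}\label{areah}
\Area(X,h_K)=\int_{\partial K}\det(1+A)=2\Area(\partial K)+\int_{\partial K}H-2\pi|\chi|.
\end{equation}
Every smooth conformal metric on $X$ is of the form $e^{-2t}h_K$, for $t$ large and $K$ smooth.

\begin{definition}[Krasnov--Schlenker~\cite{KS}]
For $h=e^{-2t}h_K$, set
\[W(h)=\Vol(K)-\tfrac14\int_{\partial K}H+t\pi\chi,\]
which depends only on $h$. The \emph{renormalized volume} is $\Volr(M)=W(h_0)$, where $h_0$ is the conformal metric of curvature $-1$ on $X$.
\end{definition}

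This is the same number as in \cite{CM}, where the metric at infinity is taken to be $h/4$. For smooth $\omega$, the conformal change formula (see Guillarmou--Moroianu--Schlenker~\cite{GMS}) reads
\begin{equation}\label{polyakov}
W(e^{2\omega}h_0)=\Volr(M)-\tfrac14\int_X(|d\omega|^2-2\omega)\,dh_0.
\end{equation}

The metric $h_C$ associated to the convex core is the Thurston metric. We write $h_C=e^{2u}h_0$. It is known that $u\geq0$ and that $h_C$ has area $2\pi|\chi|+L$, see \cite[Section~2]{BBB}. Hence
\begin{equation}\label{L}
L=\int_X(e^{2u}-1)\,dh_0.
\end{equation}

\begin{definition}
The \emph{energy at infinity} of $M$ is
\[\cE(M)=\tfrac14\int_X\big(|du|^2+e^{2u}-1-2u\big)\,dh_0\geq0.\]
\end{definition}

The next proposition is the computation behind \eqref{chain}. We include a proof since we need it as an equality.

\begin{prop}\label{prop:E}
We have $\int_{\partial K_j}H\to L$, and
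\[\Volr(M)=\Vol(C)-\tfrac12L+\cE(M).\]
\end{prop}
\begin{proof}
Write $h_{K_j}=e^{2u_j}h_0$. The point realizing the maximum in the definition of $h_K(\xi)$ is unique, so it depends continuously on $\xi$ and on $K$, for the Hausdorff distance. The differential of the maximum is computed by keeping this point fixed. Therefore $u$ is of class $C^1$ and $u_j\to u$ in $C^1(X)$. The first assertion follows from \eqref{areah}, \eqref{L} and Remark~\ref{rem:Kj}. Passing to the limit in \eqref{polyakov} with $\omega=u_j$, we get
\[\Vol(C)-\tfrac14L=\Volr(M)-\tfrac14\int_X(|du|^2-2u)\,dh_0.\]
Together with \eqref{L}, this proves the second assertion.
\end{proof}

\begin{lemma}\label{lem:jensen}
The energy vanishes if and only if $L=0$. Moreover,
\[\cE(M)\geq\frac L4-\frac{\pi|\chi|}2\log\Big(1+\frac L{2\pi|\chi|}\Big),\]
and the right-hand side is a strictly increasing function of $L\geq0$.
\end{lemma}
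\begin{proof}
By \eqref{L} and Jensen's inequality, $\int_X2u\,dh_0\leq2\pi|\chi|\log(1+L/2\pi|\chi|)$. This gives the estimate, and shows that $\cE>0$ if $L>0$. If $L=0$, then $u=0$ by \eqref{L}, because $u\geq0$.
\end{proof}

\section{Plane sections}

In this section $K\subset M$ is any compact three-dimensional submanifold with smooth boundary. It need not be convex or connected. We keep the notation $H$ for the trace of the second fundamental form $\II$ of $\partial K$, with the sign that makes it positive on small balls. Notice that $\wt K$ accumulates at infinity only on $\Lambda$.

Call a plane $P$ \emph{generic} if it is transverse to $\partial\wt K$ and $\Lambda\cap\partial P$ contains no arc. Almost every plane is generic, since the tangent planes of $\partial\wt K$ form a two-parameter family and $\Lambda$ has zero area. For generic $P$, the section $K_P=\wt K\cap P$ is bounded by a locally finite family of disjoint smooth curves. Each of them is closed or is a properly embedded line. We orient these curves so that $K_P$ is on their left, and denote by $s$ the arc length and by $\kappa$ the geodesic curvature in $P$. An end of a line accumulates on a connected subset of $\Lambda\cap\partial P$, that is, on a point. So each line has an initial point and a final point on $\partial P$, which may coincide.

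Let $E=\{(x,P)\in\cF:P\text{ generic},\ x\in\partial\wt K\}$, with the measure $ds\,dP$. Let $\theta$ be the angle between $P$ and $T_x\partial\wt K$, and let $e$ be a unit vector in their intersection. By \eqref{flag} and the coarea formula,
\[ds\,dP=\sin\theta\,dA_{\partial\wt K}(x)\,d\sigma_x(P).\]
By Meusnier's formula, $\kappa\sin\theta=\II(e,e)$. For fixed $x$, the direction of $e$ is uniformly distributed and $\sin\theta$ has mean $\pi/4$. Hence $\kappa$ is integrable on $\G E$, and
\begin{equation}\label{crofton}
\int_{\G E}ds\,dP=\frac\pi4\Area(\partial K),\qquad\int_{\G E}\kappa\,ds\,dP=\frac12\int_{\partial K}H.
\end{equation}

Let $Z$ be the space of pairs $(P,c)$, where $c$ is a closed component of $\partial K_P$, with the measure induced by $dP$. Put $\epsilon_c=1$ if the disk bounded by $c$ is on its left, and $\epsilon_c=-1$ otherwise. The mean number of closed curves, counted with sign, is
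\[n(K)=\int_{\G Z}\epsilon_c\,dP.\]

We next attach to each component $c$ of $\partial K_P$ a function $w_c$ on $P$. Each point of $\partial P$, other than an endpoint of $c$, lies on a definite side of $c$. Let $\one_c$ be the indicator function of the left side, including its ideal points. If $c$ is a line and $x\in P$, let $\hat x\in\partial P$ be the end of the geodesic that starts at the initial point of $c$ and passes through $x$. If $c$ is closed, let $\hat x$ be any point of $\partial P$. For almost every $x$, set
\[w_c(x)=\one_c(x)-\one_c(\hat x).\]
When $c$ has two distinct endpoints, $w_c$ is the signed indicator function of the region between $c$ and the geodesic with the same endpoints.

\begin{lemma}\label{lem:transport}
The integral $n(K)$ converges absolutely, the function $\sum_c|w_c(x)|$ is integrable on $\G\cF$, and
\[\int_{\G\cF}\sum_cw_c(x)\,dA_P(x)\,dP=\frac12\int_{\partial K}H-2\pi n(K).\]
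\end{lemma}
\begin{proof}
Split $E=E_0\cup E_1$, according to whether $x$ lies on a closed curve or on a line. If $c$ is closed and bounds the disk $B$, then $w_c=\epsilon_c\one_B$, and Gauss--Bonnet gives
\[\int_c\kappa\,ds=\epsilon_c\big(2\pi+\Area(B)\big).\]
Since $\kappa$ is integrable, mass transport to $Z$ shows that $2\pi+\Area(B)$ is integrable on $\G Z$. It also shows that the closed curves contribute $\int_{\G E_0}\kappa-2\pi n(K)$ to the left-hand side. By \eqref{crofton}, it remains to prove that the lines contribute $\int_{\G E_1}\kappa$.

Let $c$ be a line. Identify $P$ with the upper half-plane, preserving orientation, so that the initial point of $c$ is $\infty$. This chart is unique up to real translations and dilations, and the constructions below do not depend on it. Write $c(s)=a(s)+ib(s)$, and let $\alpha(s)$ be a continuous determination of the argument of $c'(s)$. Then
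\begin{equation}\label{kappa}
a'/b=\cos\alpha,\qquad\kappa=\alpha'+\cos\alpha.
\end{equation}

Consider on the set $\{(s,t):t>b(s)\}$ the signed measure $m_c=a'(s)\,t^{-2}\,ds\,dt$. Its image under $(s,t)\mapsto c(s)$ is $\cos\alpha\,ds$, and the image of $|m_c|$ is at most $ds$. By the area formula, its image under $(s,t)\mapsto a(s)+it$ has density
\[x\longmapsto\sum_{a(s)=\mathrm{Re}\,x,\ b(s)<\mathrm{Im}\,x}\mathrm{sgn}\,a'(s)\]
with respect to $dA_P$. This sum counts the crossings of $c$ with the vertical ray from $x$ down to $\hat x$. A crossing has sign $+1$ when the ray passes from the left of $c$ to its right, and sign $-1$ otherwise. So the density equals $w_c(x)$ almost everywhere.

We now sum $m_c$ over all lines in $P$ and integrate against $dP$. The result is an invariant measure, of finite variation modulo $\Gamma$ by \eqref{crofton}. Mass transport, applied to its two projections, shows that the sum of $|w_c|$ over the lines is integrable, and that the lines contribute $\int_{\G E_1}\cos\alpha$. In view of \eqref{kappa}, we have to prove that
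\begin{equation}\label{zero}
\int_{\G E_1}\alpha'\,ds\,dP=0.
\end{equation}

For this we need a canonical determination of $\alpha$, which we obtain as in Hopf's proof of the Umlaufsatz. Since $c$ is embedded, $c(s)-c(s')$ has a continuous argument $\Theta(s',s)$ on $\{s'<s\}$. It extends to the diagonal as an argument of $c'(s)$. When $s'\to-\infty$, the modulus of $c(s)-c(s')$ tends to infinity while its imaginary part stays below $b(s)$. Hence $\Theta(s',s)\notin\frac\pi2+2\pi\mathbb Z$ for all sufficiently negative $s'$, locally uniformly in $s$. There is therefore a unique choice of $\Theta$ such that, for every $s$, we have $\Theta(s',s)\in(-\frac{3\pi}2,\frac\pi2)$ when $s'$ is sufficiently negative. Setting $\alpha(s)=\Theta(s,s)$, we get a real-valued Borel function on $\G E_1$.

Motion at unit speed along the lines is a flow $\phi_t$ on $\G E_1$ which preserves the finite measure $ds\,dP$. By \eqref{kappa}, $\alpha'$ is integrable. So the function
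\[\alpha\circ\phi_1-\alpha=\int_0^1\alpha'\circ\phi_t\,dt\]
is integrable, and has the same integral as $\alpha'$. Let $\alpha_N$ be the truncation of $\alpha$ at $\pm N$. Then $\alpha_N\circ\phi_1-\alpha_N$ has integral zero, and it is dominated by $|\alpha\circ\phi_1-\alpha|$. Letting $N\to\infty$ proves \eqref{zero}.
\end{proof}

\begin{prop}\label{prop:key}
For every $K$ as above,
\[0\leq\Vol(K)-\frac12\int_{\partial K}H+2\pi n(K)\leq\nu(M).\]
The second inequality is an equality if $\wt K$ is convex and contains $\wt C$.
\end{prop}
\begin{proof}
By \eqref{flag} and Lemma~\ref{lem:transport}, the middle term is the integral over $\G\cF$ of
\[F(x,P)=\one_{K_P}(x)-\sum_cw_c(x),\]
where the sum is finite almost everywhere. On the other hand, $\nu$ is the integral of $\one_{Q_P}(x)$. We compare the two functions at almost every $(x,P)$.

Call \emph{far side} of a curve $c$ the side that does not contain $x$, and let $\vartheta_c\in[0,2\pi]$ be the angle subtended at $x$ by its ideal points. We may assume that no $\vartheta_c$ equals $\pi$, as this only excludes countably many geodesics in $P$. We claim that
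\[w_c(x)\neq0\iff\vartheta_c>\pi.\]
Indeed, $w_c(x)\neq0$ means that $\hat x$ is on the far side. If $c$ is closed or has equal endpoints, then $\vartheta_c\in\{0,2\pi\}$ and the claim is clear. Otherwise, $\hat x$ is opposite to an endpoint of $c$ as seen from $x$. It therefore lies in the longer of the two arcs determined by the endpoints, and the claim follows again.

The components of $P\setminus\partial K_P$ are the vertices of a tree, whose edges are the curves $c$. Let $R_0$ be the component containing $x$, and let $S$ be the finite set of curves with $\vartheta_c>\pi$. If $c'$ separates $x$ from $c$, then $\vartheta_{c'}\geq\vartheta_c$. If neither of two curves separates $x$ from the other, their far sides are disjoint, so they cannot both belong to $S$. Hence $S=\{c_1,\dots,c_k\}$ is the set of edges of a path $R_0,R_1,\dots,R_k$ in the tree, with $k\geq0$.

Put $\eta_i=1$ if $R_i\subset K_P$ and $\eta_i=0$ otherwise. The point $x$ is on the same side of $c_i$ as $R_{i-1}$, and $K_P$ is on the left of $c_i$. Thus $w_{c_i}(x)=\eta_{i-1}-\eta_i$. The sum telescopes, and
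\[F(x,P)=\eta_k\in\{0,1\}.\]

Suppose that $x\notin Q_P$, and let $J\subset\partial P\setminus\Lambda$ be an arc as in \eqref{gap}. A thin collar of $J$ in $P$ misses $\wt K$, so it lies in a single component $R$, which is outside $K_P$. Since $J$ subtends an angle greater than $\pi$, a curve belongs to $S$ exactly when $R$ is on its far side. Hence $R_k=R$ and $F(x,P)=0$. We have proved that $0\leq F\leq\one_{Q_P}$, which gives both inequalities.

Finally, suppose that $\wt K$ is convex and contains $\wt C$, and let $x\in Q_P$. Then $K_P$ is connected and contains $Q_P$, so the far side of any curve $c$ is disjoint from $Q_P$. The rays from $x$ to $\Lambda\cap\partial P$ lie in $Q_P$, so no ideal point of that side belongs to $\Lambda$. By \eqref{gap}, $\vartheta_c\leq\pi$. Thus $S$ is empty and $F(x,P)=1$.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{thm:main}
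Every convex co-compact hyperbolic $3$-manifold $M$ satisfies
\[\Vol(C)-\tfrac12L=\nu(M)-\mu(M),\qquad\Volr(M)=\nu(M)+\cE(M)-\mu(M).\]
\end{theorem}
\begin{proof}
Take $K=K_j$ as in Remark~\ref{rem:Kj}, and let $P$ be generic. If $\partial P$ contains a point of $\Lambda$, the rays in $P$ to this point are asymptotic to $\wt C$, so they end up inside $\wt K_j$. The convex set $K_P$ is then unbounded and has no closed boundary curve. If $\partial P\subset\Omega$, then $K_P$ is empty or is a compact disk. Therefore $n(K_j)$ is the measure modulo $\Gamma$ of the set
\[\{P:\partial P\subset\Omega,\ P\cap\wt K_j\neq\emptyset\}.\]
These sets have finite measure modulo $\Gamma$ by Lemma~\ref{lem:transport}, and they decrease to $\cP_{\mathrm{sep}}$. So $\mu$ is finite and $2\pi n(K_j)\to\mu$. Proposition~\ref{prop:key} gives
\[\Vol(K_j)-\frac12\int_{\partial K_j}H+2\pi n(K_j)=\nu.\]
Letting $j\to\infty$ and using Proposition~\ref{prop:E}, we obtain both formulas.
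\end{proof}

This already shows that $\Volr\geq0$ whenever there is no separating circle. To go further, we examine the term $\nu$.

\begin{theorem}\label{thm:nu}
Let $M$ be a convex co-compact hyperbolic $3$-manifold.
\begin{enumerate}
\item We have $\nu(M)=0$ if and only if $\Lambda$ has Hausdorff dimension $\delta\leq1$.
\item We have $\nu(M)\geq\frac12v_3\|DM\|$.
\item The infimum of $\nu=\Vol(C)-\frac12L+\mu$ over all convex co-compact structures on the interior of $\overline M$ is $\frac12v_3\|DM\|$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) If $\delta\leq1$, then $\cH^1(\Lambda)<\infty$. By Eilenberg's coarea inequality, applied to the spherical distance from each point of the sphere, almost every circle meets $\Lambda$ in a finite set. Let $\cP'$ be the set of planes for which $\Lambda\cap\partial P$ is finite and has at least three points. The sum of the Busemann functions of these points has a unique minimum on $P$, which defines an equivariant map $\cP'\to\bH^3$. Take $K=K_1$. For generic $P\in\cP'$, the convex set $K_P$ is unbounded and different from $P$, so its boundary has infinite length. But $\G E$ has finite measure by \eqref{crofton}. By mass transport, $\cP'$ is a null set. Hence $Q_P$ has zero area for almost every $P$, and $\nu=0$.

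Now let $\delta>1$. We use Marstrand's slicing theorem \cite[Theorem~10.10]{Mat}: if a planar Borel set has positive finite $\cH^\delta$-measure, then a set of lines of positive measure meets it in sets of dimension $\delta-1$. Sending any point $q\in\Omega$ to infinity, we see that a positive measure of the circles through $q$ meet $\Lambda$ in infinite sets. By Fubini's theorem, the same holds for a positive measure of all circles. For the corresponding planes $Q_P$ has positive area, so $\nu>0$ by \eqref{flag}.

(2) If $\overline M$ is a handlebody, then $\|DM\|=0$. Otherwise, removing from $\overline M$ the characteristic compression body of Bonahon~\cite{Bon} leaves a compact submanifold $N\subset M$ with the following properties. Its boundary is incompressible in $M$, each component of $\overline M\setminus N$ contains a component of $X$, and $\overline M$ is homeomorphic to $N$ with some $1$-handles attached. Consequently $DM$ is a connected sum of the components of $DN$ and of copies of $S^1\times S^2$. Simplicial volume is additive under connected sums and vanishes for Seifert manifolds. Hence $\|DM\|=\|DN_0\|$, where $N_0$ is the union of the components of $N$ that are not $I$-bundles. We may assume that $N_0\neq\emptyset$.

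A compact region of $M$ bounded by components of $\partial N$ contains no component of $X$, so it is a union of components of $N$. It follows that no two components of $\partial N_0$ are parallel, and that none of them bounds a twisted $I$-bundle. By Freedman--Hass--Scott~\cite{FHS}, their least area representatives, which lie in the convex core, are embedded and pairwise disjoint. Thus $N_0$ is isotopic to a compact submanifold $K$ whose boundary is minimal and incompressible in $M$.

The components of $\partial\wt K$ are simply connected. A closed component of $\partial K_P$ would therefore bound a compact minimal disk in $\partial\wt K$. By the maximum principle this disk would lie in $P$, which is impossible for generic $P$. So $n(K)=0$, and Proposition~\ref{prop:key} gives
\[\Vol(K)\leq\nu(M).\]
Agol--Storm--Thurston~\cite[Section~7]{AST} proved that a compact hyperbolic $3$-manifold $K$ with minimal boundary satisfies $\Vol(K)\geq\frac12v_3\|DK\|$. Applying this to each component of $K$ proves (2).

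(3) For handlebodies, apply (1) to a Schottky group with $\delta<1$. In general, let $N_i$ be the components of $N$. They have incompressible boundary. By Storm~\cite{St} (see also \cite{BBB}), they carry convex co-compact structures $M_i=\Gamma_i\backslash\bH^3$ whose convex core volumes are as close as we wish to $\frac12v_3\|DN_i\|$. Since $\nu$ is at most the volume of the core, it suffices to construct structures $M^\varepsilon$ on the interior of $\overline M$ such that
\begin{equation}\label{limsup}
\limsup_{\varepsilon\to0}\nu(M^\varepsilon)\leq\sum_i\nu(M_i).
\end{equation}

We use the upper half-space model, with coordinates $(\zeta,t)$. For each foot of a $1$-handle on $N_i$, choose a point $z\in\Omega(\Gamma_i)\cap\bC$ above the appropriate boundary component. Choose these points and a radius $r>0$ so that the closed disks $B(z,r)$ lie in $\Omega(\Gamma_i)$ and all their $\Gamma_i$-translates are pairwise disjoint. For $\varepsilon\leq r/4$, let $M_i^\varepsilon$ be $M_i$ minus the open half-spaces over the disks $B(z,\varepsilon)$. For each handle, with feet $z$ and $z'$, glue the two corresponding boundary planes by the map $\zeta\mapsto z+\varepsilon^2/(\zeta-z')$. By the Klein--Maskit combination theorems \cite[Chapter~VII]{Mas}, the result $M^\varepsilon$ is a convex co-compact structure on the interior of $\overline M$.

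In the chart of $M_i$, the limit set of $M^\varepsilon$ lies in the union of $\Lambda(\Gamma_i)$ and the translates of the disks $B(z,\varepsilon)$. The part lying in $B(z,\varepsilon)$ is the image under the gluing map of a set disjoint from $B(z',r)$. So the limit set is contained in the compact set
\[\Lambda_\varepsilon=\Lambda(\Gamma_i)\cup\bigcup_{z}\Gamma_i\cdot B(z,\varepsilon^2/r).\]
Define $p_\varepsilon$ like $p$, with $\Lambda_\varepsilon$ in place of $\Lambda$. Then $\nu(M^\varepsilon)\leq\sum_i\int_{M_i^\varepsilon}p_\varepsilon$. As $\varepsilon\to0$, the sets $\Lambda_\varepsilon$ decrease to the union of $\Lambda(\Gamma_i)$ and a countable set, which almost every plane through a given point avoids. By \eqref{gap}, $p_\varepsilon$ decreases pointwise to the function $p$ of $M_i$.

To deduce \eqref{limsup} by dominated convergence, we check that the supports of $p_\varepsilon|_{M_i^\varepsilon}$ lie in a fixed set of finite volume. They are contained in the convex hull of $\Lambda_\varepsilon$. Outside the sets $U_z=\{|\zeta-z|<r/4,\ t<r/4\}$ they therefore lie in a fixed compact subset of $M_i$. The disks of radius $r/4$ externally tangent to $B(z,\varepsilon^2/r)$ have interiors disjoint from $\Lambda_\varepsilon$. So a point of the hull in $U_z$ satisfies
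\[|\zeta-z|\leq(\varepsilon^2+4t^2)/r.\]
On $M_i^\varepsilon$ we also have $\varepsilon^2\leq|\zeta-z|^2+t^2$. Together these inequalities give $|\zeta-z|\leq7t^2/r$, and this condition defines a subset of $U_z$ of finite hyperbolic volume.
\end{proof}

\begin{corollary}\label{cor:pos}
Let $M$ be a convex co-compact hyperbolic $3$-manifold whose limit set is not separated by any round circle in $\Omega$. Then
\[\Volr(M)\geq\tfrac12v_3\|DM\|\geq0.\]
The first inequality is an equality if and only if $\partial C$ is totally geodesic, and $\Volr(M)=0$ if and only if $M$ is Fuchsian.
\end{corollary}
\begin{proof}
Here $\mu=0$, so $\Volr=\nu+\cE\geq\frac12v_3\|DM\|+\cE$. By Lemma~\ref{lem:jensen}, equality in the statement forces $L=0$. Conversely, if $L=0$ then $\Volr=\Vol(C)$. In that case either $C$ is a closed totally geodesic surface, so that $M$ is Fuchsian and $\Vol(C)=\|DM\|=0$, or the double of $C$ is a closed hyperbolic manifold and $2\Vol(C)=v_3\|DM\|>0$.
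\end{proof}

When separating circles do exist, the formula measures their effect. Denote by $\ell$ the infimum of the lengths of the closed curves that are essential in $\partial C$ and null-homotopic in $M$. Thus $\ell=\infty$ when the boundary is incompressible.

\begin{corollary}\label{cor:bounds}
Every convex co-compact hyperbolic $3$-manifold satisfies
\[\tfrac12v_3\|DM\|-\frac{\pi|\chi|}2\log\Big(1+\frac\mu{\pi|\chi|}\Big)\leq\Volr(M)+\frac\mu2\leq\Vol(C)\]
and
\[\Volr(M)\geq\tfrac12v_3\|DM\|-\frac{\pi^3|\chi|}\ell.\]
\end{corollary}
\begin{proof}
Since $\nu\leq\Vol(C)$, Theorem~\ref{thm:main} gives $L\geq2\mu$. The upper bound now follows from \eqref{chain}. The first lower bound follows from Theorems~\ref{thm:main} and~\ref{thm:nu}, on replacing $L$ by $2\mu$ in Lemma~\ref{lem:jensen}.

For $P\in\cP_{\mathrm{sep}}$, the curve $P\cap\partial\wt C$ separates points of $\Lambda$ in the topological sphere $\partial\wt C\cup\Lambda$. It is thus essential in $\partial\wt C$ and has length at least $\ell$. By convexity, the boundary of $P\cap\wt K_j$ is at least as long. Mass transport and \eqref{crofton} give
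\[\frac{\mu\,\ell}{2\pi}\leq\frac\pi4\Area(\partial K_j)\longrightarrow\frac{\pi^2|\chi|}2.\]
So $\mu\leq\pi^3|\chi|/\ell$, and the last inequality follows from $\Volr\geq\nu-\mu$.
\end{proof}

\begin{remark}
The coefficient $\frac12$ of $\mu$ cannot be changed. For Schottky groups contained in $\mathrm{PSL}_2(\mathbb R)$ we have $\Vol(C)=\nu=0$, hence $\mu=L/2$. This quantity is unbounded in each genus, and $\Volr=-\mu/2+O(\log\mu)$ as $\mu\to\infty$.
\end{remark}

We finish by showing that Corollary~\ref{cor:pos} does apply to manifolds with compressible boundary.

\begin{prop}
There is a manifold with compressible boundary whose deformation space contains a non-empty open set of convex co-compact structures with no separating circle. All of them have $\Volr>0$.
\end{prop}
\begin{proof}
Divide the vertices of a cube inscribed in the sphere at infinity into two regular tetrahedra. Choose disjoint smooth Jordan curves $J_1,J_2$, each passing through the vertices of one tetrahedron. The convex hulls of $J_1$ and $J_2$ both contain the center of the cube in their interior. Approximate $J_i$ by a closed chain of small disks, in which consecutive disks meet orthogonally and the others are disjoint. The group generated by the reflections in their boundaries has a quasi-Fuchsian subgroup $\Gamma_i$ of finite index. Its limit set $\Lambda_i$ lies in the chain and meets every disk. If the disks are small enough, then $\Lambda_1$ and $\Lambda_2$ are disjoint, and their convex hulls have a common interior point.

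Take a Jordan curve separating $\Lambda_1$ from $\Lambda_2$, and let $D_i$ be the closed disk that it bounds on the side of $\Lambda_i$. The compact set $D_2$ lies in $\Omega(\Gamma_1)$, so it meets only finitely many of its $\Gamma_1$-translates. By residual finiteness we may replace $\Gamma_1$ by a subgroup of finite index for which these translates are pairwise disjoint, without changing $\Lambda_1$. We do the same for $\Gamma_2$ and $D_1$. By the combination theorem, $\Gamma=\langle\Gamma_1,\Gamma_2\rangle$ is convex co-compact and isomorphic to $\Gamma_1*\Gamma_2$. In particular its boundary is compressible.

Suppose that $\Gamma$ has a separating circle. The translates of $\Lambda_1$ and $\Lambda_2$ are connected and their union is dense in $\Lambda$. So each of them lies on one side of the circle, and both sides occur. These translates are indexed by the vertices of the Bass--Serre tree of $\Gamma_1*\Gamma_2$, which is connected. Hence some adjacent pair $\gamma\Lambda_1,\gamma\Lambda_2$ lies on opposite sides. The plane bounded by the circle then separates their convex hulls, a contradiction.

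Limit sets vary continuously under quasiconformal deformation, so the same argument applies to all groups near $\Gamma$. None of them is Fuchsian, and Corollary~\ref{cor:pos} gives $\Volr>0$.
\end{proof}

\end{document}
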